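\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[textwidth=14.5cm,textheight=22.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newcommand{\fin}{\hfill$\square$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\Conv}{\mathrm{Conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the boundary metric of the convex core of\\ anti-de Sitter spacetimes in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Résumé}
Nous démontrons en toute dimension l'unicité conjecturée par Mess en dimension $2+1$ : un espace-temps anti-de Sitter quasi-fuchsien est déterminé par les métriques marquées des deux composantes du bord de son c\oe ur convexe. Le c\oe ur peut être remplacé par un convexe compact quelconque.

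\vskip 0.5\baselineskip
\noindent{\bf Abstract}
We prove in every dimension the uniqueness statement conjectured by Mess in dimension $2+1$: a quasi-Fuchsian anti-de Sitter spacetime is determined by the marked metrics induced on the two boundary components of its convex core. The core may be replaced by any compact convex subset. Neither smoothness nor strict convexity is assumed.

\section{Introduction}

An anti-de Sitter spacetime is a time-oriented Lorentzian manifold of constant curvature $-1$. Among the maximal globally hyperbolic ones with compact Cauchy hypersurfaces, the \emph{quasi-Fuchsian} spacetimes are those whose limit set is acausal (see Section~\ref{sec:convex}). By Barbot \cite{Bar}, this is the case whenever the fundamental group is Gromov hyperbolic. A subset of such a spacetime $M$ is \emph{convex} if its preimage in the universal cover is non-empty and convex. A compact convex subset $K$ is bounded by two Cauchy hypersurfaces, $\partial^+K$ in the future and $\partial^-K$ in the past, and each inherits a length metric. The smallest such $K$ is the \emph{convex core}. We allow $\partial^+K=\partial^-K$, which happens for the core of a Fuchsian spacetime.

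In dimension $2+1$, Mess \cite{Mess} conjectured that the two boundary metrics of the convex core can be prescribed and that they determine $M$; see \cite{BBD} for the same question on larger convex subsets. Existence is due to Diallo \cite[Appendix]{BDMS} for the core and to Tamburelli \cite{Tam} for smooth boundaries. Prosanov \cite{Pro} obtained uniqueness for polyhedral boundaries under a smallness assumption. Recently Prosanov, Schlenker and Smith \cite{PSS} proved uniqueness for smooth strongly convex boundaries, and deduced Mess's other conjecture, on bending laminations. Thurston's analogous conjecture on the boundary metric of hyperbolic convex cores has been proved by Dular and Schlenker \cite{DS}. All these results are three-dimensional. In higher dimension, Monclair, Schlenker and Tholozan \cite{MST} constructed quasi-Fuchsian spacetimes whose Cauchy hypersurfaces carry no hyperbolic metric. Their examples come in families along which the future boundary metric of the core is constant, so one boundary component does not suffice. We know of no earlier uniqueness theorem in dimension $n+1\geq4$.

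In this paper we compare two spacetimes directly, without deforming one into the other. We push each boundary outwards by a flow that shortens curves. We then count the coincidences between one boundary and the flow of the other, after a generic isometry. All coincidences have the same index, and a degree computation shows that there are exactly two. If the boundaries were isometric without being congruent, we could produce three.

Several ingredients have antecedents. The monotonicity of lengths along the gradient lines of a time function with convex levels appears in Barbot, Béguin and Zeghib \cite{BBZ} and in Belraouti \cite[Proposition~4.2]{Bel}; we need a strict, non-smooth version which continues beyond the Cauchy horizon. Index arguments for rigidity go back to Cauchy and Cohn-Vossen, and He and Schramm \cite{HS} count fixed points in a similar way for circle domains. The closest precedent is \cite{PSS}, where the Poincaré--Hopf theorem is applied to an infinitesimal deformation of a surface, shown to be generically non-zero on the limit curve. Our estimate on limit sets uses an area argument of Pozzetti, Sambarino and Wienhard \cite{PSW}. Finally, viewing a pair of isometric hypersurfaces as one isotropic submanifold is classical; see \cite{Pog,Sev}. Our result is the following.

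\begin{theo}\label{main}
Let $M_1,M_2$ be quasi-Fuchsian anti-de Sitter spacetimes of dimension $n+1$, where $n\geq2$. Let $K_i\subset M_i$ be compact convex subsets, for instance the convex cores. Let
$$f^+:\partial^+K_1\to\partial^+K_2,\qquad f^-:\partial^-K_1\to\partial^-K_2$$
be isometries for the induced length metrics, which induce the same isomorphism $\pi_1M_1\to\pi_1M_2$ up to conjugation. Then $f^+$ and $f^-$ are restrictions of a single isometry $M_1\to M_2$ preserving the time orientation.
\end{theo}

\section{Convex subsets of quasi-Fuchsian spacetimes}\label{sec:convex}

For the background recalled here, see \cite{ABBZ,BM} and \cite[Section~3]{MST}. Let $\R^{n,2}$ be $\R^{n+2}$ with the form $\ip vv=v_1^2+\dots+v_n^2-v_{n+1}^2-v_{n+2}^2$, and let $|\cdot|$ be the Euclidean norm. Anti-de Sitter space is $\A=\{\ip vv=-1\}$. Its boundary $\partial\A$ is the set of null rays, which we represent by null vectors with $|\xi|=1$. Let $B$ be the open unit ball of $\R^n$. Sending $(z,t)$ to the ray of
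$$\big(2z,\ (1+|z|^2)\cos t,\ (1+|z|^2)\sin t\big)$$
defines the universal covering $\overline B\times\R\to\A\cup\partial\A$. The metric becomes
\begin{equation}\label{metric}
\frac{4|dz|^2-(1+|z|^2)^2dt^2}{(1-|z|^2)^2},
\end{equation}
and $t$ increases towards the future. For $v,w\in\A$ put
$$\sigma(v,w)=\tfrac12\ip{v-w}{v-w}=-1-\ip vw .$$
If $v,w$ have coordinates $(z,t),(z',t')$, and $d$ is the distance of the round hemisphere $\big(B,4|dz|^2/(1+|z|^2)^2\big)$, then
\begin{equation}\label{sign}
\sigma(v,w)\ \text{ has the sign of }\ \cos(t-t')-\cos d(z,z').
\end{equation}

An \emph{acausal sphere} is a topological $(n-1)$-sphere $\Lambda\subset\partial\A$ such that $\ip\xi\eta<0$ for all distinct $\xi,\eta\in\Lambda$. It lifts to the graph of a $1$-Lipschitz function on $\partial B$. Put
$$\Omega=\{v\in\A:\ \ip v\xi<0\text{ for all }\xi\in\Lambda\},$$
and let $\Conv(\Lambda)\subset\Omega$ be the set of points of $\A$ that are positive combinations of points of $\Lambda$. A quasi-Fuchsian spacetime is a quotient $M=\Gamma\backslash\Omega$, where $\Gamma\subset O(n,2)$ is discrete and torsion-free, preserves the time orientation and $\Lambda$, and acts cocompactly on $\Conv(\Lambda)$.

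\begin{prop}\label{anosov}{\em \cite{BM,DGK}, \cite{GGKW}.}
The group $\Gamma$ is Gromov hyperbolic and projective Anosov, and its limit map identifies $\partial\Gamma$ with $\Lambda$. In particular, if $\gamma_j\to\xi$ and $\gamma_j^{-1}\to\eta$ in $\Gamma\cup\partial\Gamma$, with $\xi,\eta\in\partial\Gamma$, then $\gamma_j/\|\gamma_j\|$ converges to the map $v\mapsto-\ip v\eta\,\xi$. \fin
\end{prop}

Let $K\subset M$ be compact and convex. Its preimage $C\subset\Omega$ is the trace on $\A$ of a convex cone. By Proposition~\ref{anosov} the closure of $C$ is $C\cup\Lambda$, so $C\supset\Conv(\Lambda)$. This closure lifts to a region $\{\tau^-(z)\le t\le\tau^+(z)\}$, where $\tau^\pm$ are continuous on $\overline B$ and agree on $\partial B$. The graphs $S^\pm$ of $\tau^\pm$ over $B$ cover $\partial^\pm K$.

We state everything for $S^+$; the case of $S^-$ follows by reversing time. For $q\in S^+$, let $N(q)$ be the closed convex cone of vectors $\nu\in T_q\A=q^\perp$ that are zero or future causal and satisfy $\ip\nu w\geq0$ for all $w\in C$. A \emph{unit normal} at $q$ is an element of $N(q)$ with $\ip\nu\nu=-1$.

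\begin{lemm}\label{normals}
\begin{enumerate}
\item The span of $\Lambda$ is $\R^{n,2}$ or the orthogonal of a timelike vector.
\item For $q\in S^+$, the set $N(q)\setminus\{0\}$ is non-empty and consists of timelike vectors. The unit normals over a compact subset of $S^+$ form a compact set.
\item On each compact subset of $S^+$ we have $\sigma(q,w)\geq c|q-w|^2$ for some $c>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\nu=(\nu',\nu'')\in\R^n\times\R^2$ be a non-zero vector with $\ip\nu\cdot\geq0$ on $\Lambda$. If $\nu'\ne0$, test it against the point $\xi\in\Lambda$ lying over $-\nu'/|\nu'|$. We find $|\nu''|\geq|\nu'|$, with equality only if $\nu$ is a multiple of $\xi$. So $\nu$ is timelike or proportional to a point of $\Lambda$. The latter is impossible if $\nu$ is orthogonal to a point of $\Omega$. In particular $\Lambda^\perp$ is negative definite. As the span of $\Lambda$ contains timelike vectors, we get (1). Separating $C$ from the future cone at $q$ gives a non-zero element of $N(q)$. Since $N$ has closed graph, (2) follows.

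Let $\nu_q,\nu_w$ be unit normals at distinct points $q,w$. Then $\ip{\nu_q}{w-q}\geq0\geq\ip{\nu_w}{w-q}$. Hence $w-q$ is orthogonal to a convex combination of $\nu_q$ and $\nu_w$, as well as to $w+q$. When $q,w\to q_0$, every limit of $(w-q)/|w-q|$ is therefore a spacelike vector of $T_{q_0}\A$. This proves (3) locally. By \eqref{sign}, $\tau^+$ strictly decreases the distance $d$ locally, hence globally because the hemisphere is convex. So $\sigma>0$ off the diagonal, and (3) follows by compactness.
\end{proof}

Thus the length metric of $S^\pm$ is locally bi-Lipschitz to the Euclidean one. At a point $q$ where $S^\pm$ is differentiable, the nearby support planes converge to the tangent plane, so the length distance from $q$ to $w$ is asymptotic to $\sqrt{2\sigma(q,w)}$ as $w\to q$. An isometry between two such hypersurfaces is therefore locally bi-Lipschitz and preserves the first fundamental form almost everywhere.

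From now on we assume the hypotheses of Theorem~\ref{main}. Identify the two fundamental groups with one group $\Gamma$, with holonomies $\rho_1,\rho_2$. Equivariant lifts of $f^\pm$ identify $S_1^\pm$ and $S_2^\pm$ with one abstract space $S^\pm$. Put
$$S=S^+\sqcup S^-,\qquad \Sigma=S^+\sqcup\partial\Gamma\sqcup S^- .$$
We topologize $\Sigma$ as the union of the two closed balls $S_1^\pm\cup\Lambda_1$ along their boundary. It is an $n$-sphere, which we orient. The inclusions and the limit maps give two equivariant maps
$$x_1,x_2:\Sigma\to\A\cup\partial\A .$$
Both are continuous, by Proposition~\ref{anosov} and the compactness of $\Gamma\backslash S$. On $S$ they are locally Lipschitz, and almost everywhere
$$\ip{dx_1}{dx_1}=\ip{dx_2}{dx_2}=:\I .$$

\section{Limit sets in general position}

The map $x_2\circ x_1^{-1}$ between the limit sets need not be Lipschitz. Its graph can nevertheless be avoided.

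\begin{prop}\label{generic}
For almost every $g\in O(n,2)$, we have $gx_1(p)\neq x_2(p)$ for all $p\in\Sigma$.
\end{prop}

\begin{proof}
We restrict $g$ to a compact subset of $O(n,2)$. This group is transitive on $\partial\A$ and on $\A$. So if $D,D'$ are balls of radius $r$, the set of $g$ such that $gD\cap D'\ne\emptyset$ has Haar measure $O(r^n)$ for balls in $\partial\A$, and $O(r^{n+1})$ for balls in a fixed compact part of $\A$. A compact subset of $S$ is covered by $O(r^{-n})$ sets whose images under $x_1$ and $x_2$ have diameter at most $r$. This settles the case $p\in S$.

Fix a Cayley graph of $\Gamma$ and a large number $R$. Let $U_\gamma\subset\partial\Gamma$ be the set of endpoints of geodesic rays that start at $\gamma^{-1}$ and meet the closed ball of radius $R$ about the identity. We use two standard consequences of hyperbolicity.
\begin{itemize}
\item[(a)] For each $j$, the shadows $\gamma U_\gamma$ with $|\gamma|=j$ cover $\partial\Gamma$, with multiplicity bounded independently of $j$.
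\item[(b)] If $\gamma_j^{-1}\to\eta\in\partial\Gamma$, then for large $j$ the sets $U_{\gamma_j}$ avoid a fixed neighbourhood of $\eta$ and contain a fixed non-empty open set.
\end{itemize}

Fix $i\in\{1,2\}$ and take a Cartan decomposition $\rho_i(\gamma)=kak'$, with $k,k'\in O(n)\times O(2)$ and
$$a=\mathrm{diag}(\lambda,\mu,1,\dots,1,\mu^{-1},\lambda^{-1}),\qquad\lambda\geq\mu\geq1 .$$
In this proof, coordinates refer to a fixed Euclidean orthonormal basis $e_1,\dots,e_{n+2}$ that diagonalizes $a$; the plane spanned by $e_{n+1},e_{n+2}$ is totally isotropic. Put $r_i=1/\lambda$ and $l_i=\mu/\lambda$.

By Proposition~\ref{anosov}, $l_i\to0$ as $|\gamma|\to\infty$. By the same proposition and (b), for $|\gamma|$ large, $|\rho_i(\gamma)\xi|/\lambda$ is uniformly bounded below on $x_i(U_\gamma)$. Thus the first coordinate is uniformly bounded away from zero on $k'x_i(U_\gamma)$. It follows that
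\begin{equation}\label{tube}
x_i(\gamma U_\gamma)\ \text{ lies within distance $O(r_i)$ of two arcs of length $O(l_i)$,}
\end{equation}
centred at $\pm ke_1$.

Next we bound the area of this set from below. Put $\pi(\xi)=(\xi_2,\dots,\xi_n)/\xi_1\in\R^{n-1}$. Two null vectors with the same image under $\pi$ are orthogonal. So $\pi$ is injective on any acausal sphere, where it is defined. We claim that the volume of $\pi(k'x_i(U_\gamma))$ is bounded below for $|\gamma|$ large. Indeed, from any divergent sequence $\gamma_j$ we can extract a subsequence along which $\gamma_j^{-1}$ and $k'_j$ converge. By (b), the maps $\pi\circ k_j'\circ x_i$ converge uniformly to an injective map on a fixed closed $(n-1)$-ball contained in the $U_{\gamma_j}$. An injective map has local degree $\pm1$, so their images eventually contain a fixed ball. This proves the claim.

Now $\pi\circ a=\mathrm{diag}(l_i,r_i,\dots,r_i)\circ\pi$, and $\pi$ is Lipschitz near $\pm e_1$. Therefore $l_ir_i^{n-2}=O\big(\mathcal H^{n-1}(x_i(\gamma U_\gamma))\big)$. The Lipschitz sphere $\Lambda_i$ has finite area, so (a) gives
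\begin{equation}\label{area}
\sum_{|\gamma|=j}l_i\,r_i^{n-2}=O(1)\qquad(j\to\infty).
\end{equation}

Given $\gamma$, suppose for instance that $r_1\geq r_2$. By \eqref{tube}, the sets $x_1(\gamma U_\gamma)$ and $x_2(\gamma U_\gamma)$ are covered respectively by $O(l_1/r_1)$ and $O(1+l_2/r_1)$ balls of radius $r_1$. Since $r_1\le l_1$, the set of $g$ for which $gx_1(\gamma U_\gamma)$ meets $x_2(\gamma U_\gamma)$ has measure $O\big(l_1r_1^{n-2}(l_1+l_2)\big)$. The symmetric bound holds if $r_2\geq r_1$. By \eqref{area}, the sum of these measures over $|\gamma|=j$ tends to $0$. We conclude by (a).
\end{proof}

\section{Contracting flow}

In this section $S^+\subset\A$ is the future boundary of a single convex set $C$. The translates of $S^+$ in the time $t$ form a foliation by convex hypersurfaces. We follow its orthogonal trajectories, adding a small drift that makes the contraction strict. Since the leaves are not smooth, we use Haddad's viability theorem.

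\begin{theo}\label{viab}{\em \cite{Had}, \cite[Chapter~4, \S2]{AC}.}
Let $Y\subset\R^m$ be locally compact, and let $F$ be an upper semicontinuous map from $Y$ to the non-empty compact convex subsets of $\R^m$. Suppose that each $F(y)$ contains a limit of vectors $(y_j-y)/h_j$ with $y_j\in Y$ and $h_j\to0^+$. Then from each point of $Y$ starts an absolutely continuous curve in $Y$, defined for a short time, with $\dot y\in F(y)$ almost everywhere. \fin
\end{theo}

\begin{prop}\label{flow}
There are a locally Lipschitz map $\Phi:S^+\times[0,\infty)\to\A$ with $\Phi(p,0)=p$, and a continuous function $\beta$, positive on $(0,\infty)$, with the following properties. Here $\tilde\Phi$ denotes the lift that starts on the graph of $\tau^+$.
\begin{enumerate}
\item For every $p$ and almost every $s$, the vector $\partial_s\Phi$ is future directed and $\ip{\partial_s\Phi}{\partial_s\Phi}\le-\frac14$.
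\item Almost everywhere, $\ip{d\Phi}{d\Phi}\le(1-4\beta(s)^4)\,\I-\frac14ds^2$.
\item $t(\tilde\Phi(p,s))\to+\infty$ as $s\to\infty$, uniformly in $p$.
\item If $p_j\to\xi\in\Lambda$, the $s_j$ are bounded, and $\Phi(p_j,s_j)$ leaves every compact subset of $\A$, then $\tilde\Phi(p_j,s_j)$ converges to the lift of $\xi$ on the graph of $\tau^+$.
\end{enumerate}
\end{prop}

These properties are preserved by $O(n,2)$, up to exchanging future and past. For (3), note that one of the functions $t\circ\tilde g\mp t$ is bounded when $\tilde g$ lifts an isometry.

\begin{proof}
We may assume that $o=(0,\dots,0,1,0)$ lies in $\Conv(\Lambda)$. The function $V(v)=-\ip vo=v_{n+1}$ is positive on $C\cup\Lambda$. By compactness there is $c>0$ with $V(v)\geq c|v|\geq c$ on $C$. Put
$$Jv=(0,\dots,0,-v_{n+2},v_{n+1}),\qquad X(v)=o-V(v)v,\qquad \beta(s)=\tfrac12\tanh(cs).$$
Both $J$ and $X$ are tangent to $\A$, and $e^{sJ}$ lifts to the translation $t\mapsto t+s$.

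Let $q\in\A$ and let $\nu\in T_q\A$ be future timelike with $\ip\nu\nu=-1$. Put $m=-\ip{Jq}{\nu}>0$, and let $X^\parallel$ be the orthogonal projection of $X(q)$ on $\nu^\perp$. Then
\begin{equation}\label{lapse}
m\geq1,\qquad|\ip X\nu|\le m,\qquad\ip{X^\parallel}{X^\parallel}\le m^2 .
\end{equation}
Indeed, $m$ is the determinant of the matrix with rows $(q_{n+1},q_{n+2})$ and $(\nu_{n+1},\nu_{n+2})$. Both of its singular values are at least $1$, because $q\cos\theta+\nu\sin\theta\in\A$ for all $\theta$. So $m$ is at least $1$ and at least the norm of the first column: $m^2\geq V^2+\ip o\nu^2$. It remains to note that $\ip X\nu=\ip o\nu$ and $\ip{X^\parallel}{X^\parallel}=V^2-1+\ip o\nu^2$.

Put $Z(q,s)=-Jq+\beta(s)X(q)$. By \eqref{lapse}, $\ip Z\nu\geq\frac12$ for all such $\nu$, so $Z$ is past timelike. Consider the problem
\begin{equation}\label{incl}
q(s)\in S^+,\qquad \dot q\in Z(q,s)+N(q),\qquad q(0)=p .
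\end{equation}

\emph{Existence.} Let $\nu$ be a unit normal at $q$, and choose $a_0$ such that $Z+a_0\nu$ is future timelike. By Lemma~\ref{normals}, $a_0|\nu|$ can be taken locally bounded, say by $A$. For small $h>0$, the path $a\mapsto\exp_q(h(Z+a\nu))$, $0\le a\le a_0$, goes from below $S^+$ to above it, so it meets $S^+$. Letting $h\to0$, we see that Theorem~\ref{viab} applies locally on $S^+\times[0,\infty)$ to
$$F(q,s)=\{(Z(q,s)+\nu,1):\ \nu\in N(q),\ |\nu|\le A\}.$$
So \eqref{incl} has local solutions from every initial time.

A normal $\nu$ at $q$ is orthogonal to the two-sided derivative at $q$ of any curve in $S^+$, since $\ip\nu\cdot$ attains its minimum there. Hence, if $\dot q=Z+a\nu$ with $\nu$ a unit normal, then $a=\ip Z\nu$. So solutions have bounded speed on compact sets. Moreover $\ip\nu o\geq0$ because $o\in C$, which gives
\begin{equation}\label{riccati}
\dot V\le V/c-\beta(s)\,(V^2-1).
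\end{equation}
As $V$ is proper on $S^+$, solutions exist for all $s\geq0$.

\emph{Contraction.} Let $q,w$ be two solutions, and differentiate $\sigma=-1-\ip qw\geq0$. The terms in $J$ cancel, and the normal terms are non-positive by the definition of $N$. What remains is
$$\dot\sigma\le-\beta\,(V(q)+V(w))\,\sigma\le-2c\beta\,\sigma .$$
Since $1/\cosh(cs)=\sqrt{1-4\beta^2}$, integration gives
\begin{equation}\label{contract}
\sigma(q(s),w(s))\le(1-2\beta(s)^2)\,\sigma(q(0),w(0)).
\end{equation}
By Lemma~\ref{normals}(3), the solution $q(p,s)$ of \eqref{incl} is thus unique and locally Lipschitz in $(p,s)$. We define
$$\Phi(p,s)=e^{sJ}q(p,s).$$

\emph{The four properties.} Property (3) holds because $\tau^+$ is bounded. Where $\dot q=Z+a\nu$, the relation $\ip{\dot q}\nu=0$ gives
$$e^{-sJ}\partial_s\Phi=Jq+\dot q=\beta X^\parallel+m\nu ,$$
and (1) follows from \eqref{lapse}. At almost every $(p,s)$ the map $q$ is moreover differentiable. For a tangent vector $(\dot p,\dot s)$, put $e=d_pq(\dot p)$. This vector lies in the spacelike space $\nu^\perp\cap q^\perp$, and its norm there satisfies $\|e\|^2\le(1-2\beta^2)\I(\dot p)$ by \eqref{contract}. Hence
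\begin{align*}
\ip{d\Phi}{d\Phi}&\le(\|e\|+\beta m|\dot s|)^2-m^2\dot s^2\\
&\le(1+2\beta^2)\|e\|^2-(\tfrac12-\beta^2)m^2\dot s^2\ \le\ (1-4\beta^4)\I(\dot p)-\tfrac14\dot s^2 ,
\end{align*}
which is (2).

Finally, the quadratic term in \eqref{riccati} shows that for each $\varepsilon>0$, the function $V(q(p,s))$ is bounded on $S^+\times[\varepsilon,\infty)$. In the situation of (4) we therefore have $s_j\to0$. Every limit point of $\tilde\Phi(p_j,s_j)$ then lies on the lift of $\Lambda$, and by (1) it lies in the causal future of the lift of $\xi$. Since $\Lambda$ is acausal, the two points are equal.
\end{proof}

\section{Coincidences}

Apply Proposition~\ref{flow} to the four boundary hypersurfaces. We obtain maps $\Phi_i:S\times[0,\infty)\to\A$ with $\Phi_i(\cdot,0)=x_i$, which move $S^+$ to the future and $S^-$ to the past. For $u=(p,s)\in S\times\R$, put
$$\big(v_1(u),v_2(u)\big)=\begin{cases}\big(x_1(p),\ \Phi_2(p,s)\big)&\text{if }s\geq0,\\ \big(\Phi_1(p,-s),\ x_2(p)\big)&\text{if }s\le0,\end{cases}$$
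and
$$\Psi(u,u')=\sigma(v_1(u),v_1(u'))-\sigma(v_2(u),v_2(u')).$$
Exchanging the two spacetimes changes the signs of $s$ and of $\Psi$. Fix lifts $\tilde x_i:\Sigma\to\overline B\times\R\subset\R^{n+1}$. They determine lifts $\tilde\Phi_i$ and $\tilde v_i$.

\begin{defi}
Let $\tilde g$ be a lift of $g\in O(n,2)$ to $\overline B\times\R$. A coincidence of $\tilde g$ is a point $u\in S\times\R$ such that $\tilde g\tilde v_1(u)=\tilde v_2(u)$.
\end{defi}

Given $\tilde g$, write $y_1=\tilde g\tilde x_1$ and $y_2=\tilde x_2$. The map $z\circ y_i$ sends each closed hemisphere of $\Sigma$ homeomorphically onto $\overline B$. Let $a_i=\pm1$ be its orientation sign on $S^+$. Let $b_1,b_2=\pm1$ be the signs of $\partial_s(t\circ\tilde g\tilde\Phi_1)$ and $\partial_s(t\circ\tilde\Phi_2)$ on $S^+$. On $S^-$ all four signs are reversed.

\begin{lemm}\label{local}
Let $u_0=(p_0,s_0)$ with $s_0>0$.
\begin{enumerate}
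\item $\Psi(u,u')>0$ for all distinct $u,u'$ near $u_0$.
\item If $u_0$ is a coincidence of $\tilde g$, it is an isolated zero of $\tilde v_2-\tilde g\tilde v_1$, of index $(-1)^na_1b_2$.
\end{enumerate}
\end{lemm}

\begin{proof}
Every point is a coincidence of some $\tilde g$, so we assume that $u_0$ is one. Use $z\circ y_1$ as the coordinate $p$, and write $y_1=(p,\tau(p))$ and $\tilde\Phi_2=(Y,T)$. Since $x_1$ and $x_2$ have the same first fundamental form, Proposition~\ref{flow}(2) gives, almost everywhere near $u_0$,
$$\ip{dv_1}{dv_1}-\ip{dv_2}{dv_2}\geq4\beta^4\,\I+\tfrac14ds^2\geq2c\,|du|^2$$
for some $c>0$. Let $\alpha^2|dz|^2-\alpha'^2dt^2$, with $\alpha,\alpha'>0$, be the metric \eqref{metric} at the point $y_1(p_0)=\tilde\Phi_2(u_0)$. Put
$$P=(\alpha p,\ \alpha'T),\qquad Q=(\alpha Y,\ \alpha'\tau).$$
All these maps are Lipschitz. Freezing the coefficients of \eqref{metric}, we therefore get $|dP|^2-|dQ|^2\geq c|du|^2$ almost everywhere on a smaller neighbourhood of $u_0$.

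By Proposition~\ref{flow}(1), $\partial_sT$ has constant sign and is bounded away from $0$ there. So $P$ is a bi-Lipschitz homeomorphism near $u_0$, with orientation sign $a_1b_2$. It follows that $Q\circ P^{-1}$ is $\kappa$-Lipschitz, with $\kappa<1$, on a ball centred at its fixed point $P(u_0)$. Thus $u_0$ is an isolated zero of $P-Q$, of index $a_1b_2$. The map $\tilde v_2-\tilde g\tilde v_1=(Y-p,T-\tau)$ is obtained from $P-Q$ by multiplying $n$ coordinates by $-1/\alpha$ and the last one by $1/\alpha'$. This gives (2). Finally, as $u,u'\to u_0$,
$$2\Psi(u,u')=|P(u)-P(u')|^2-|Q(u)-Q(u')|^2+o(|u-u'|^2),$$
which gives (1).
\end{proof}

By symmetry, $\Psi(u,u')<0$ for distinct $u,u'$ near a point with $s_0<0$.

\begin{prop}\label{two}
There is a sign $\delta=\pm1$ with the following property. If $\det g=\delta$ and $gx_1(p)\ne x_2(p)$ for all $p\in\Sigma$, then every lift of $g$ has exactly two coincidences.
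\end{prop}

\begin{proof}
Suppose that $gx_1\neq x_2$ everywhere. Then no coincidence has $s=0$. Let $\ell$ be the degree of $y_2-y_1:\Sigma\to\R^{n+1}\setminus\{0\}$. Here the unit sphere $\mathbb S^n$ is oriented so that $(\omega,r)\mapsto r\omega$ preserves the orientation on $\mathbb S^n\times(0,\infty)$. Let $n_+$ and $n_-$ be the numbers of coincidences with $s>0$ and $s<0$. We first compute $n_+$.

Write again $\tilde\Phi_2=(Y,T)$. By Proposition~\ref{flow}(3) there is $s_1$ such that, for $s\geq s_1$, the function $T(p,s)-t(y_1(p))$ has the sign of $\pm b_2$ on $S^\pm$. We claim that there is a compact set $D\subset S$ such that
\begin{equation}\label{far}
\big(\theta Y(p,s),T(p,s)\big)\neq y_1(p)\qquad\text{for }p\in S\setminus D,\ \ s\in[0,s_1],\ \ \theta\in[0,1].
\end{equation}
Otherwise equality holds along a sequence $(p_j,s_j,\theta_j)$ with $p_j\to\xi\in\partial\Gamma$. Since $|z(y_1(p_j))|\to1$, we get $\theta_j\to1$ and $|Y(p_j,s_j)|\to1$. Proposition~\ref{flow}(4) then yields $y_2(\xi)=y_1(\xi)$, a contradiction.

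Enlarge $D$ so that it contains the two points $p^\pm\in S^\pm$ where $z\circ y_1$ vanishes. Choose a continuous $\chi:\Sigma\to[0,1]$ equal to $1$ near $D$ and to $0$ near $\partial\Gamma$. The map
$$H(p,s)=\tilde\Phi_2(p,\chi(p)s)-y_1(p)$$
extends continuously to $\Sigma\times[0,s_1]$, by $y_2-y_1$ over $\partial\Gamma$. By \eqref{far} with $\theta=1$, its zeros are exactly the coincidences with $s>0$, and they lie in $D\times(0,s_1)$. By Lemma~\ref{local} they are finite in number, and
$$(-1)^na_1b_2\,n_+=\deg H(\cdot,s_1)-\ell .$$

In $H(\cdot,s_1)$, replace $Y$ by $\theta Y$ and let $\theta$ decrease from $1$ to $0$. No zero appears on $D$, where the last coordinate does not vanish. None appears on $S\setminus D$ by \eqref{far}, nor on $\partial\Gamma$, where $|z\circ y_1|=1$. We arrive at a map $G$ whose first $n$ coordinates are $-z\circ y_1$, and whose last coordinate has the sign of $\pm b_2$ at $p^\pm$. The ray through $(0,b_2)$ has $p^+$ as its only preimage. So $\deg G$ is the local degree of $(p,r)\mapsto rG(p)$ at $(p^+,1)$, which is $(-1)^na_1b_2$. Therefore
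$$n_+=1-(-1)^na_1b_2\,\ell .$$
Exchange the roles of $(y_1,\tilde g\tilde\Phi_1)$ and $(y_2,\tilde\Phi_2)$. Since $y_1-y_2$ has degree $(-1)^{n+1}\ell$, we get
$$n_-=1+a_2b_1\,\ell .$$
Hence $n_++n_-=2$ as soon as $a_1b_1=(-1)^na_2b_2$.

The signs $a_1,b_1$ depend only on the connected component of $g$. Composing $g$ with a reflection of one coordinate of $z$ changes $a_1$ only, and composing it with $t\mapsto-t$ changes $b_1$ only. So $a_1b_1\det g$ is constant on $O(n,2)$, and the condition above prescribes $\det g$.
\end{proof}

To produce coincidences, equip $E=\R^{n,2}\oplus\R^{n,2}$ with the bilinear form $\ip{v_2}{w_2}-\ip{v_1}{w_1}$, of signature $(n+2,n+2)$. The vectors $\zeta(u)=(v_1(u),v_2(u))$ are isotropic, and the product of $\zeta(u)$ and $\zeta(u')$ is $\Psi(u,u')$.

Let $\mathcal L$ be the manifold of maximal isotropic subspaces of $E$. Choose coordinates $(\omega_+,\omega_-)\in\R^{n+2}\times\R^{n+2}$ in which the form is $|\omega_+|^2-|\omega_-|^2$. The elements of $\mathcal L$ are then the spaces $L_k=\{\omega_+=k\omega_-\}$ with $k\in O(n+2)$. So $\mathcal L$ has two components, and an isometry of $E$ exchanges them exactly when its determinant is $-1$. This has two consequences.
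\begin{itemize}
\item[(i)] An isotropic subspace $W$ of dimension less than $n+2$ is contained in elements of both components. To pass from one to the other, reflect in a non-isotropic vector of $W^\perp$.
\item[(ii)] The graphs $\{(v,gv)\}$ of the $g\in O(n,2)$ with $\det g=\delta$ form a dense open subset of one component $\mathcal L_\delta$. Indeed, being a graph over the first factor is a Zariski open condition, and the graph of $g$ is the image of the diagonal under $1\oplus g$.
\end{itemize}

\begin{lemm}\label{stable}
Let $U$ be a neighbourhood of $u_0=(p_0,s_0)$, where $s_0\ne0$, and let $L\in\mathcal L$ contain $\zeta(u_0)$. Then every $L'\in\mathcal L$ close to $L$ meets $\zeta(U)$.
\end{lemm}

\begin{proof}
By symmetry assume $s_0>0$. Rescale $\zeta(u)$ by a positive factor so that its components $\omega_\pm(u)$ lie on the unit sphere $\mathbb S^{n+1}$. Lemma~\ref{local}(1) says that
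$$|\omega_+(u)-\omega_+(u')|<|\omega_-(u)-\omega_-(u')|$$
for distinct $u,u'$ near $u_0$. By invariance of domain, $\omega_-$ is a local homeomorphism at $u_0$, and $h=\omega_+\circ\omega_-^{-1}$ strictly decreases distances. If $L=L_k$, then $k^{-1}h$ fixes $\omega_-(u_0)$, so it sends a small closed ball centred at this point into its interior. So does $k'^{-1}h$ for $k'$ close to $k$. By Brouwer's theorem it has a fixed point, which gives $u\in U$ with $\zeta(u)\in L_{k'}$.
\end{proof}

\begin{cor}\label{triple}
Let $D\subset S^+$ be open, connected and relatively compact, and put $U=D\times(-\varepsilon,\varepsilon)$. If $\varepsilon$ is small enough, $U$ does not contain three distinct points $u_j=(p_j,s_j)$ such that $s_1\ne0$, $s_2\neq0$ and
$$\Psi(u_1,u_2)=\Psi(u_1,u_3)=\Psi(u_2,u_3)=0 .$$
\end{cor}

\begin{proof}
We have $\ip{x_i(p)}{x_i(p')}\le-1$ on $S^+\times S^+$. Choose $\varepsilon$ so that $\ip{v_i(u)}{v_i(u')}<0$ on $U\times U$ for $i=1,2$. The segment from $v_i(u)$ to $v_i(u')$ then consists of timelike vectors, and defines a path in $\A$. The lift of this path that starts at $\tilde v_i(u)$ ends at $\tilde v_i(u')$, because this holds for $u=u'$ and $U$ is connected.

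Suppose that three such points exist, and choose disjoint open neighbourhoods $U_j\subset U$ of them. The $\zeta(u_j)$ span an isotropic subspace of dimension at most $3<n+2$. By (i) it lies in some $L\in\mathcal L_\delta$. By Lemma~\ref{stable}, all elements of an open neighbourhood $\mathcal V\subset\mathcal L_\delta$ of $L$ meet $\zeta(U_1)$ and $\zeta(U_2)$.

Take $u_3'\in U_3$ close to $u_3$ and with non-zero last coordinate. Writing $L=L_k$ and modifying $k$ by a small rotation, we find an element of $\mathcal V$ containing $\zeta(u_3')$. By Lemma~\ref{stable} again, all elements of some non-empty open subset of $\mathcal V$ meet the three sets $\zeta(U_j)$. By (ii) and Proposition~\ref{generic}, one of them is the graph of an isometry $g$ satisfying the hypotheses of Proposition~\ref{two}.

We thus have $gv_1=v_2$ at three distinct points of $U$. Choose the lift $\tilde g$ for which the first is a coincidence. Since $g$ sends segments to segments, the first paragraph shows that the other two are coincidences of the same lift. This contradicts Proposition~\ref{two}.
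\end{proof}

\noindent\textit{Proof of Theorem \ref{main}.}
We first show that
\begin{equation}\label{gram}
\ip{x_1(p)}{x_1(q)}=\ip{x_2(p)}{x_2(q)}\qquad\text{for all }p,q\in S^+.
\end{equation}
Suppose this fails. After exchanging the two spacetimes if necessary, we have $\Psi((p,0),(q,0))<0$ for some $p,q$. Choose $D$ containing $p$ and $q$, and $\varepsilon$, as in Corollary~\ref{triple}. Put $u_1=(p,s_1)$ with $s_1\in(0,\varepsilon)$ small. By continuity, $\Psi(u_1,(q,0))<0$. On the other hand, $x_2(p)$ and $\Phi_2(p,s_1)$ are joined by a short timelike curve, so
$$\Psi(u_1,(p,0))=-\sigma\big(\Phi_2(p,s_1),x_2(p)\big)>0 .$$

Let $\mathcal A\subset D$ be an embedded arc from $p$ to $q$. For small $\eta\in(0,s_1)$, the function $\Psi(u_1,\cdot)$ on the rectangle $\mathcal A\times[-\eta,\eta]$ is positive on the side over $p$ and negative on the side over $q$. Its zero set separates these two sides. It therefore contains a compact connected set $\mathcal Z$ joining the other two, from a point $u_+$ with $s=\eta$ to a point $u_-$ with $s=-\eta$. Note that $u_1\notin\mathcal Z$.

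Assume $\Psi(u_+,u_-)\le0$. By Lemma~\ref{local}, $\Psi(u_+,\cdot)$ is positive on a punctured neighbourhood of $u_+$. If it had no zero on $\mathcal Z\setminus\{u_+\}$, the sets $\{u_+\}\cup\{\Psi(u_+,\cdot)>0\}$ and $\{\Psi(u_+,\cdot)<0\}$ would disconnect $\mathcal Z$. So it has such a zero $u_3$, and the triple $(u_1,u_+,u_3)$ contradicts Corollary~\ref{triple}. If $\Psi(u_+,u_-)>0$, we argue in the same way with $u_-$, near which $\Psi(u_-,\cdot)$ is negative. This proves \eqref{gram}. The same argument applies to $S^-$.

The span of $x_i(S^+)$ contains $\Lambda_i$, so it is non-degenerate by Lemma~\ref{normals}(1). By \eqref{gram} and Witt's theorem, there is $g^+\in O(n,2)$ with $g^+x_1=x_2$ on $S^+$, and hence on $\partial\Gamma$. We may assume that $g^+$ preserves the time orientation. Indeed, if it does not, then $x_2(S^+)$ lies both in the past and in the future of any of its tangent planes. It is then totally geodesic, and we compose $g^+$ with the reflection that fixes it. In the same way we obtain $g^-$ for $S^-$.

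An isometry that preserves the time orientation and fixes every ray of an acausal sphere is the identity. Indeed, its eigenvalues $c_\xi>0$ on these rays satisfy $c_\xi c_{\xi'}=1$ for $\xi\neq\xi'$, so they are all equal to $1$, and we conclude by Lemma~\ref{normals}(1). This applies to $(g^-)^{-1}g^+$, so that $g^+=g^-=:g$. It also applies to $\rho_2(\gamma)^{-1}g\rho_1(\gamma)g^{-1}$ for each $\gamma\in\Gamma$. Thus $g$ conjugates $\rho_1$ to $\rho_2$ and sends $\Omega_1$ onto $\Omega_2$. It descends to an isometry $M_1\to M_2$ extending $f^+$ and $f^-$. \fin

\end{document}
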